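\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Nv}{\mathcal{N}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{A Lefschetz hyperplane theorem for special cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\KOMAoptions{abstract=on}

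\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a standard arithmetic quotient, compact or not, of the symmetric space of $\mathrm O(p,q)$, $\mathrm U(p,q)$ or $\mathrm{Sp}(p,q)$, with $p\geq2$ and $p+q\geq4$. We show that for all but finitely many of the special cycles $Z$ attached to positive vectors, the pair $(X,Z)$ is $(p-1)$-connected. This gives a Lefschetz theorem with arbitrary local coefficients, valid in all coverings of $X$ at once. We deduce it from the fact that the preimage of $Z$ in the symmetric space has the homotopy type of an infinite wedge of $(p-1)$-spheres. In particular, the range is sharp.
\end{abstract}

\tableofcontents

\section{Introduction}

Beginning with a note of Oda \cite{Oda}, much work has been devoted to the \emph{Lefschetz properties} of locally symmetric spaces. The guiding idea is that the totally geodesic subspaces of an arithmetic manifold should detect its cohomology in low degrees, as hyperplane sections do for a projective variety. The most important subspaces of this kind are the special cycles of Kudla and Millson \cite{KM}; see \cite{GT} for a recent survey.

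For Shimura varieties, results in this direction were obtained by Harris and Li \cite{HL}, Clozel and Venkataramana \cite{CV}, and Venkataramana \cite{Ve}. Nair \cite{Na} treated non-compact ball quotients. Bergeron \cite{Be} and Bergeron and Clozel \cite{BC} used the theory of automorphic forms to include orthogonal groups that are not of Hermitian type. These theorems assert that a class with \emph{complex} coefficients has non-zero pullback to \emph{some} Hecke translate of a smaller locally symmetric space. The theorem of Lefschetz, on the other hand, concerns a single subspace and is a statement about homotopy. It therefore also controls torsion classes, local systems and the fundamental group.

For special cycles, the homotopical statement is available in a few situations. If $X$ is a compact Shimura variety and the cycles are divisors, then they become ample by equidistribution, cf.\ \cite{MT,KoM}, and the classical theorem applies. If $X$ is a compact real hyperbolic manifold, a sufficiently dense hypersurface cuts $X$ into cells. Neither argument has a counterpart in higher codimension, where, even in the Hermitian case, the cycles have negative normal bundles and do not come with global equations. The closest result in higher codimension that we know of is due to van der Kallen and Looijenga \cite{vdKL}. They proved, by means of the arithmetic of symplectic lattices, that the moduli space $\mathcal A_g$ and its locus of decomposable abelian varieties form a $(g-2)$-connected pair.

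\bigskip

In this paper we prove the hyperplane theorem in its homotopical form for the special cycles attached to positive vectors for the orthogonal, unitary and quaternionic unitary groups, and we determine its exact range.

\bigskip

Let $\K$ be $\R$, $\C$ or $\mathbb H$, and let $V$ be a Hermitian space over $\K$ of signature $(p,q)$. We assume throughout that
\[
p\geq 2,\qquad q\geq 1,\qquad p+q\geq4 .
\]
Let $\D$ be the space of negative $q$-planes in $V$. We fix a Hermitian lattice over a totally real field which gives rise to $V$, and a torsion-free subgroup $\Gamma$ of finite index in its group of units; see Section~\ref{sec:cycles} for the precise setting. We do not assume that $\Gamma$ is a congruence subgroup or that $X=\Gamma\backslash\D$ is compact.

A rational positive line $\ell\subset V$ defines the subspace $\D(\ell)=\{z\in\D: z\perp\ell\}$, of real codimension $q\dim_\R\K$. Its image $Z(\ell)$ in $X$ is called a \emph{special cycle}. It is immersed, and in general it has many self-intersections. Our main result is

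\begin{theorem}\label{thm:main}
There is a finite set of exceptional special cycles in $X$ with the following property. Let $Z$ be a special cycle which is not exceptional or, more generally, a finite union of special cycles of which at least one is not exceptional. Then the pair $(X,Z)$ is $(p-1)$-connected. It is not $p$-connected.
\end{theorem}

Exceptions do occur: if $Z(\ell)$ is embedded, then its fundamental group has infinite index in $\Gamma$. We obtain Theorem~\ref{thm:main} from a description of the preimage $\Zt$ of $Z$ in $\D$, which is reminiscent of the Solomon--Tits theorem.

\begin{theorem}\label{thm:wedge}
For $Z$ as in Theorem~\ref{thm:main}, the space $\Zt$ is homotopy equivalent to a wedge of infinitely many spheres of dimension $p-1$.
\end{theorem}

Since this is a statement about the universal covering, one cycle serves for all levels.

\begin{corollary}\label{cor:coh}
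Let $Z$ be as in Theorem~\ref{thm:main}. Let $X'\to X$ be any connected covering, $Z'$ the preimage of $Z$, and $M$ any local system of abelian groups on $X'$. Then
\[
H^i(X',M)\longrightarrow H^i(Z',M)
\]
is bijective for $i\leq p-2$ and injective for $i=p-1$. Further, $Z'$ is connected, and $\pi_1(Z')\to\pi_1(X')$ is surjective, and bijective if $p\geq3$.
\end{corollary}

We stress that $Z'$ is the singular subspace of $X'$, while the earlier work cited above concerns the immersed manifolds. For compact Shimura varieties and rational coefficients the two restriction maps have the same kernel, and we obtain a theorem of Oda's type for one fixed cycle, uniformly in the level (Corollary~\ref{cor:oda}). With torsion coefficients the self-intersections cannot be dispensed with: at principal congruence level, pullback to a single immersed manifold is never injective, even in degree one (Remark~\ref{rem:torsion}).

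\bigskip

The proof has three parts. First, a theorem of Mozes and Shah \cite{MS} shows that a large cycle passes close to every point of the thick part of $X$, in nearly every possible direction. Second, we use this to push discs into $\Zt$. We triangulate a disc finely and assign a sheet of $\Zt$ to each vertex, in such a way that the sheets belonging to a simplex are quantitatively transverse. Up to $p$ such sheets must meet, and this is where the range comes from. Arguments by general position are familiar from homological stability, see e.g.\ \cite{Vo}; the quantitative use made of them here is in the spirit of Thurston's jiggling \cite{Th} and Donaldson's estimated transversality \cite{Do}.

The third part deals with the cusps, where no fixed cycle is dense. We show that spheres can be moved, inside $\Zt$, into a thick part which does not depend on $Z$. This is a homotopical version of the non-divergence theorem of Dani and Margulis \cite{DM}. We prove it with a flow that lengthens the short lattice vectors, as in Ash's well-rounded retraction \cite{Ash}.

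\bigskip

Two natural questions are not settled here. We do not know whether the immersed manifolds of all special cycles, taken together, detect torsion cohomology in a range of degrees. Nor do we prove the holomorphic counterpart of Theorem~\ref{thm:main}, which for compact quotients of $\mathrm U(p,q)$ would say that $X\setminus Z$ has coherent cohomological dimension at most $p(q-1)$.

\section{Special cycles}

\subsection{The symmetric space}

We regard $V$ as a right $\K$-vector space, with a form $(\cdot,\cdot)$ that is linear in the second variable. Let $G$ be $\mathrm{SO}_0(p,q)$, $\mathrm{SU}(p,q)$ or $\mathrm{Sp}(p,q)$, according to $\K$. We identify $T_z\D$ with $\Hom_\K(z,z^\perp)$ and write $d$ for the distance in the invariant metric given by the Hilbert--Schmidt norm.

For $z\in\D$ and $x\in V$ we write $x=x_++x_-$ with $x_+\in z^\perp$ and $x_-\in z$. The majorant at $z$ is
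\[
|x|_z^2=(x_+,x_+)-(x_-,x_-),
\]
and we omit the subscript when $z$ is clear. We have $|(x,y)|\leq|x|_z|y|_z$. Since $p\geq2$, the group $G$ acts transitively on the pairs $(z,x)$ with $x$ a unit vector in $z^\perp$.

For a subspace $W\subset V$ put
\[
\D(W)=\{z\in\D: z\perp W\}.
\]
This set is non-empty if and only if $W$ is positive definite, in which case we call $W$ \emph{positive}. It is then the symmetric space of $W^\perp$, and so it is contractible. Clearly $\D(W)\cap\D(W')=\D(W+W')$.

We measure the position of $W$ relative to $z$ by its \emph{tilt}
\[
\tau_z(W)=\sup_{0\neq w\in W}\frac{|w_-|}{|w_+|}\in[0,\infty],\qquad \tau_z(0)=0 .
\]
Thus $W$ is positive if and only if $\tau_z(W)<1$, and $z\in\D(W)$ if and only if $\tau_z(W)=0$. We denote by $W_+$ the projection of $W$ to $z^\perp$.

\begin{lemma}\label{lem:tilt}
\begin{itemize}
\item[(i)] For each $\eps>0$ there is $\delta>0$ such that $\tau_z(W)\leq\frac12$ and $d(z,z')<\delta$ imply $\tau_{z'}(W)\leq\tau_z(W)+\eps$.
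\item[(ii)] There is a constant $C$ such that $d(z,W^\perp)\leq C$ whenever $\dim W=p$ and $\tau_z(W)\leq\frac12$.
\item[(iii)] Let $0<\eta\leq1$ and $0<\eps\leq\eta/2$. Let $W$ be positive, and let $x\in z^\perp$ be a unit vector at distance at least $\eta$ from $W_+$. If $|\lambda-x|_z<\eps$, then $\lambda\notin W$ and
\[
\tau_z(W+\lambda\K)\leq\frac5\eta\bigl(\tau_z(W)+\eps\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (i) and (ii) we may fix $z$, by homogeneity. The subspaces with $\tau_z(W)\leq\frac12$ form a compact set of positive subspaces, and both claims follow by continuity.

For (iii) let $u=w+\lambda c$ with $w\in W$ and $c\in\K$. Then
\[
|u_+|\geq|w_++xc|-\eps|c|\geq\tfrac12\eta|c| .
\]
In particular $\lambda\notin W$. As $|\lambda_+|\leq2$, we get $|w_+|\leq|u_+|+2|c|\leq5|u_+|/\eta$. Hence
\[
|u_-|\leq\tau_z(W)|w_+|+\eps|c|\leq\frac5\eta\bigl(\tau_z(W)+\eps\bigr)|u_+| . \qedhere
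\]
\end{proof}

\subsection{Arithmetic quotients}\label{sec:cycles}

Let $F$ be a totally real field. According to $\K$, let $E$ be $F$ itself, a CM extension of $F$, or a totally definite quaternion algebra over $F$. Let $V_E$ be a Hermitian space over $E$ whose completion at one real place of $F$ is $V$ and which is positive definite at the other real places. We fix an order $\mathcal O\subset E$ and a full $\Z$-lattice $L\subset V_E$ with $(L,L)\subset\mathcal O$.

Let $\Gamma$ be a torsion-free subgroup of finite index in the stabilizer of $L$ in $G$. By \cite{BHC}, it is a lattice in $G$, and $X=\Gamma\backslash\D$ is compact if $F\neq\Q$.

A line in $V$ is \emph{rational} if it is spanned by a vector in $V_E$. An \emph{arrangement} is a non-empty $\Gamma$-invariant set $\A$ of rational positive lines which consists of finitely many orbits. We put
\[
\Zt=\bigcup_{\ell\in\A}\D(\ell),\qquad Z=\Gamma\backslash\Zt .
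\]
The union is locally finite. Indeed, let $\lambda\in L$ be positive. If $\D(\gamma\lambda\K)$ meets a given compact set, then the lattice vector $\gamma\lambda$ is bounded at all real places of $F$, which leaves finitely many possibilities.

\subsection{The nerve}\label{sec:nerve}

Let $\Nv$ be the simplicial complex with vertex set $\A$ whose simplices are the finite sets of lines with positive span. It is the nerve of the covering of $\Zt$ by the $\D(\ell)$.

We need an explicit homotopy equivalence between $\Zt$ and $\Nv$. By \cite{Lo} we can triangulate $\Zt$ so that each $\D(\ell)$ is a subcomplex. Let $N_\ell\subset\Zt$ be the open star of $\D(\ell)$ in the barycentric subdivision. An intersection of sets $N_\ell$ is the open star of the corresponding intersection of the $\D(\ell)$, and it deformation retracts onto the latter. So the $N_\ell$ form an open covering with nerve $\Nv$, all of whose non-empty intersections are contractible. By the nerve theorem \cite[Section 4.G]{Ha}, a subordinate partition of unity defines a homotopy equivalence
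\[
\nu:\Zt\longrightarrow\Nv .
\]
By construction,
\begin{equation}\label{eq:nu}
\nu(z)\ \text{lies in the simplex}\ \{\ell\in\A: z\in N_\ell\}.
\end{equation}

Let $\mathcal P$ be the order complex of the poset of non-zero positive subspaces spanned by lines in $\A$. It has dimension at most $p-1$.

\begin{lemma}\label{lem:poset}
The spaces $\Zt$ and $\mathcal P$ are homotopy equivalent.
\end{lemma}

\begin{proof}
Taking spans is an order-preserving map from the simplices of $\Nv$ to this poset. The simplices whose span lies in a given $W$ are the faces of a single simplex. So the map is a homotopy equivalence by Quillen's fibre lemma \cite[Theorem 10.5]{Bj}.
\end{proof}

\section{The thick part}

If $F\neq\Q$ we put $\Omega=\D$. If $F=\Q$ we put
\[
\Omega=\{z\in\D:\ |x|_z>\tfrac12\ \text{for all}\ x\in L\setminus\{0\}\}.
\]
In both cases $\Omega$ is open and $\Gamma$-invariant. Its image in $X$ is relatively compact, by Mahler's criterion when $F=\Q$. Note that $\Omega$ does not depend on an arrangement. As usual, $(-1)$-connected means non-empty.

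\begin{proposition}\label{prop:thick}
Let $W\subset V$ be a positive subspace of dimension $j$, where $0\leq j\leq p-1$. Then $\D(W)\cap\Omega$ is $(p-j-2)$-connected.
\end{proposition}

There is nothing to prove if $F\neq\Q$, so for the rest of this section we let $F=\Q$. For $z\in\D(W)$ and $x\in V$ we write
\[
x=x_W+x'+x_-,\qquad x_W\in W,\quad x'\in W^\perp\cap z^\perp,\quad x_-\in z .
\]
The component $x_W$ does not depend on $z$. If $x$ is isotropic, then
\begin{equation}\label{eq:iso}
\tfrac12|x|_z^2=|x_-|^2=|x_W|^2+|x'|^2 .
\end{equation}

\begin{lemma}\label{lem:flow}
There is a complete smooth vector field $\xi$ on $\D(W)$ such that, for every $x\in L$,
\[
\xi\bigl(|x'|^2\bigr)=2|x'|^2\qquad\text{and}\qquad \xi\bigl(|x|_z^2\bigr)\geq0
\]
at all points $z$ with $|x|_z\leq\frac34$.
\end{lemma}

\begin{proof}
A tangent vector to $\D(W)$ at $z$ is a linear map $t:z\to W^\perp\cap z^\perp$. If $(e_k)$ is an orthonormal basis of $z$, then the vectors $e_k+s\,te_k$ are orthonormal up to $O(s^2)$. Differentiating $|x_-|^2=\sum_k|(e_k,x)|^2$ in the direction $t$ therefore gives
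\begin{equation}\label{eq:derivative}
t\bigl(|x_-|^2\bigr)=-2\operatorname{Re}\,(tx_-,x').
\end{equation}

Fix $z_0\in\D(W)$. If $x,y\in L$ have length less than $1$ at $z_0$, then $|(x,y)|<1$. Since $F=\Q$, the non-zero elements of $\mathcal O$ have absolute value at least $1$, and so $(x,y)=0$. Hence these vectors span a totally isotropic subspace $I\subset V$.

For any $z\in\D(W)$ the map $x\mapsto x_-$ is injective on $I$, by \eqref{eq:iso}. Define $t_z$ by
\[
t_z(x_-)=-x'\qquad(x\in I),
\]
and by $t_z=0$ on the orthogonal complement of the image of $I$ in $z$. This is a smooth vector field, and it has operator norm at most $1$, again by \eqref{eq:iso}. By \eqref{eq:iso} and \eqref{eq:derivative} it satisfies the two required relations for all $x\in I$. For $z$ near $z_0$, the space $I$ contains every $x\in L$ with $|x|_z\leq\frac34$.

The two relations and the bound on the norm are preserved under convex combinations. So we can patch these local solutions by a partition of unity. The resulting vector field is bounded, hence complete.
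\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thick}]
Let $0\leq k\leq p-j-1$. A map $S^{k-1}\to\D(W)\cap\Omega$ extends to a map $g:B^k\to\D(W)$; for $k=0$ we take any point of $\D(W)$. We deform $g$ into $\Omega$ while keeping its boundary in $\Omega$. Since $\Omega$ is open, we may assume that $g$ is smooth.

For a non-zero isotropic $x\in L$ consider
\[
B_x=\{z\in\D(W): x'=0\}=\{z\in\D(W): x-x_W\in z\}.
\]
The vector $x-x_W$ is non-zero. If it is negative, then $B_x$ is a submanifold of real codimension $(p-j)\dim_\R\K>k$, and otherwise $B_x$ is empty. The isometry group of $W^\perp$ acts transitively on $\D(W)$. So by Sard's theorem, after a small translation, $g$ misses all of the countably many $B_x$.

Now apply the flow of $\xi$ in positive time. By Lemma~\ref{lem:flow}, a lattice vector of length greater than $\frac12$ keeps this property. In particular, the flow maps $\D(W)\cap\Omega$ into itself. Only finitely many non-zero $x\in L$ have length at most $\frac12$ at some point of the compact set $g(B^k)$. They are isotropic, so there is $c>0$ such that $|x'|\geq c$ on $g(B^k)$ for all of them. As long as such a vector has length at most $\frac12$ along a trajectory, we have $|x'|\geq ce^{s}$ at time $s$. Hence the flow has moved $g(B^k)$ into $\Omega$ once $ce^s>\frac12$.
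\end{proof}

\section{Dense arrangements}

We fix three constants. Choose $0<\eta\leq1$ such that, for any $2^{2^p}$ proper subspaces of the definite space $\K^p$, some unit vector has distance at least $\eta$ from all of them. This is possible because the measure of the $\eta$-neighbourhood of a hyperplane in the unit sphere tends to zero with $\eta$. Put
\begin{equation}\label{eq:eps}
\eps=\tfrac12(\eta/15)^p,
\end{equation}
and let $\delta$ be the number attached to $\eps$ by Lemma~\ref{lem:tilt}(i).

\begin{definition}
An arrangement $\A$ is \emph{dense} if for every $z\in\Omega$ and every unit vector $x\in z^\perp$ there is a vector $\lambda$ on a line of $\A$ with $|\lambda-x|_z<\eps$.
\end{definition}

An arrangement which contains a dense one is again dense.

\subsection{Large cycles are dense}

\begin{proposition}\label{prop:dense}
All but finitely many $\Gamma$-orbits of rational positive lines are dense arrangements.
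\end{proposition}

This is a standard application of the following result, see \cite[Theorem 1.1 and its corollaries]{MS}. It rests on Ratner's measure classification and on \cite{DM}.

\begin{theorem}[Mozes--Shah]\label{thm:MS}
Let $\mu_n$ be probability measures on $\Gamma\backslash G$, each invariant and ergodic under a unipotent one-parameter subgroup. Assume that their supports meet a fixed compact set. Then a subsequence converges to a probability measure $\mu$ whose support is a single orbit of the stabilizer of $\mu$ in $G$. Along this subsequence there are $h_n\to1$ in $G$ such that $\operatorname{supp}\mu_n\subset(\operatorname{supp}\mu)h_n$ for all large $n$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Fix $z_0\in\D$ and a unit vector $e\in z_0^\perp$. Let $H$ be the identity component of the stabilizer of $e$, and let $N$ be the stabilizer of the line $e\K$. By our assumptions on the signature, $H$ is semisimple without compact factors, and $e^\perp$ is a non-trivial irreducible real representation of $H$. In particular, $e\K$ is the only $H$-invariant line in $V$.

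We have $\mathfrak g=\mathfrak n\oplus\mathfrak m$, where $H$ acts trivially on $\mathfrak n/\mathfrak h$, the summand $\mathfrak m$ is isomorphic to $e^\perp$, and $[\mathfrak m,\mathfrak m]=\mathfrak n$. So a subalgebra containing $\mathfrak h$ either equals $\mathfrak g$ or lies in $\mathfrak n$. Consequently,
\begin{equation}\label{eq:maximal}
\text{a closed subgroup $\Lambda$ with $H\subset\Lambda\subsetneq G$ lies in $N$.}
\end{equation}
Indeed, $e\K$ is then the only line invariant under the identity component of $\Lambda$.

Let $\ell_n$ be rational positive lines in pairwise distinct orbits. It suffices to show that $\Gamma\ell_n$ is dense for some $n$. Write $\ell_n=g_ne\K$ with $g_n\in G$. By \cite{BHC}, the orbit $Y_n=\Gamma g_nH$ is closed and carries an $H$-invariant probability measure $\mu_n$. By the Mautner phenomenon, $\mu_n$ is ergodic under any unipotent one-parameter subgroup of $H$ which projects non-trivially to each simple factor. We have $g_nHz_0=\D(\ell_n)$, and this meets $\Omega$ by Proposition~\ref{prop:thick}. So each $Y_n$ meets the compact set
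\[
Y_\Omega=\{\Gamma g: gz_0\in\overline\Omega\},
\]
and Theorem~\ref{thm:MS} applies. Let $\mu$ be the limit along a subsequence, $\Lambda\supset H$ its stabilizer, and $\Gamma g\Lambda$ its support.

Suppose that $\Lambda\neq G$. By \eqref{eq:maximal}, for large $n$ the connected analytic manifold $g_nH$ is covered by the countably many closed analytic submanifolds $\gamma gNh_n$, $\gamma\in\Gamma$. It therefore lies in one of them. This gives $h_nHh_n^{-1}\subset N$, so $H$ preserves $h_n^{-1}e\K$, and hence $h_n\in N$. But then $g_n\in\Gamma gN$, so that $\ell_n$ lies in the orbit of $ge\K$ for all large $n$. This is a contradiction, and $\mu$ is the Haar measure.

Let $B=\{b\in G:|be-e|_{z_0}<\eps\}$. As $Y_\Omega$ is compact, for large $n$ in our subsequence the orbit $Y_n$ meets $yB$ for every $y\in Y_\Omega$. Given $z\in\Omega$ and a unit vector $x\in z^\perp$, choose $g'\in G$ with $(z,x)=(g'z_0,g'e)$. Then $g'b\in\Gamma g_nH$ for some $b\in B$. The vector $\lambda=g'be$ lies on a line in $\Gamma\ell_n$, and $|\lambda-x|_z=|be-e|_{z_0}<\eps$.
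\end{proof}

\subsection{General position}

A \emph{labelling} of a set of vertices of a simplicial complex is a map $a$ from this set to $\A$. If all vertices of a simplex $\sigma$ are labelled, we write $W_\sigma$ for the span of their labels. A labelling of all vertices defines a simplicial map to $\Nv$ precisely when every $W_\sigma$ is positive.

\begin{proposition}\label{prop:label}
Let $\A$ be dense. Let $K$ be a finite simplicial complex of dimension at most $p-1$ in which each vertex has at most $2^p$ neighbours. For each vertex $v$ let $z_v\in\Omega$ be given, with $d(z_v,z_w)<\delta$ for adjacent $v,w$.

Suppose that a set $K_0$ of vertices is labelled, and that for every simplex $\sigma$ with all vertices in $K_0$ the space $\D(W_\sigma)$ contains a point at distance less than $\delta$ from $z_v$ for some $v\in\sigma$. Then the labelling extends to all vertices in such a way that
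\begin{itemize}
\item[(i)] every simplex $\sigma$ has a vertex $v$ with $\tau_{z_v}(W_\sigma)\leq\frac12$, so that $W_\sigma$ is positive;
\item[(ii)] the labels of a simplex without vertices in $K_0$ are linearly independent.
\end{itemize}
\end{proposition}

Note that nothing is assumed about the angles between the given labels.

\begin{proof}
Put $t_k=(15/\eta)^k\eps$. By \eqref{eq:eps} we have $\eps\leq t_k\leq\frac12$ for $0\leq k\leq p$. We label the vertices outside $K_0$ one at a time, and we maintain the following property:
\begin{quote}
$(*)$\quad if $\sigma$ is a fully labelled simplex with $k$ vertices outside $K_0$, then $\tau_{z_w}(W_\sigma)\leq t_k$ for some $w\in\sigma$.
\end{quote}
At the start, $(*)$ holds by the hypothesis and Lemma~\ref{lem:tilt}(i).

Let $v$ be the next vertex and put $z=z_v$. Consider the fully labelled simplices $\sigma$, including the empty one, for which $\sigma\cup\{v\}$ is a simplex. There are at most $2^{2^p}$ of them. Each has at most $p-1$ vertices, so $(W_\sigma)_+$ is a proper subspace of $z^\perp$. By the choice of $\eta$ there is a unit vector $x\in z^\perp$ at distance at least $\eta$ from all these subspaces. By density there is a line $\lambda\K\in\A$ with $|\lambda-x|_z<\eps$, and we take it as the label of $v$.

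If such a $\sigma$ has $k$ vertices outside $K_0$, then $\tau_z(W_\sigma)\leq t_k+\eps$ by $(*)$ and Lemma~\ref{lem:tilt}(i). Lemma~\ref{lem:tilt}(iii) now gives $\lambda\notin W_\sigma$ and
\[
\tau_z(W_{\sigma\cup\{v\}})\leq\frac5\eta(t_k+2\eps)\leq t_{k+1}.
\]
So $(*)$ is preserved, and (i) follows. Since the new label never lies in $W_\sigma$, we also obtain (ii).
\end{proof}

\section{The homotopy type of a dense arrangement}

In this section $\A$ is a dense arrangement.

\subsection{Connectivity}

We first move spheres away from the cusps.

\begin{lemma}\label{lem:push}
For $0\leq i\leq p-2$, every map $S^i\to\Zt$ is homotopic in $\Zt$ to a map with values in $\Zt\cap\Omega$.
\end{lemma}

\begin{proof}
The composite of the given map with $\nu$ is homotopic to a simplicial map $a:K\to\Nv$, for some triangulation $K$ of $S^i$. Since $\nu$ is a homotopy equivalence, it suffices to construct $f:K\to\Zt\cap\Omega$ with $\nu\circ f\simeq a$.

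A $k$-simplex of the barycentric subdivision of $K$ is a chain $\beta=(\sigma_0\subsetneq\dots\subsetneq\sigma_k)$ of simplices of $K$. Put
\[
C(\beta)=\D(W_{\sigma_0})\cap\Omega\subset\Zt .
\]
If $\beta'$ is a face of $\beta$, then $C(\beta')\subset C(\beta)$. The simplex $\sigma_0$ has at most $i+1-k\leq p-1-k$ vertices. So $C(\beta)$ is $(k-1)$-connected by Proposition~\ref{prop:thick}. By induction on $k$ we obtain a map $f$ which sends every $\beta$ into $C(\beta)$.

Both $a$ and $\nu\circ f$ send $\beta$ into the union of those simplices of $\Nv$ which contain $a(\sigma_0)$. For $a$ this is clear, and for $\nu\circ f$ it follows from \eqref{eq:nu}. These unions are cones, and they decrease when $\beta$ is replaced by a face. Hence the two maps are homotopic by the carrier lemma \cite[Lemma 10.1]{Bj}.
\end{proof}

\begin{proposition}\label{prop:conn}
The space $\Zt$ is $(p-2)$-connected.
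\end{proposition}

\begin{proof}
Let $0\leq i\leq p-2$ and $Q=[0,1]^{i+1}$. We show that every map $f:\partial Q\to\Zt$ is null-homotopic. By Lemma~\ref{lem:push} we may assume that $f$ takes values in $\Omega$. By Proposition~\ref{prop:thick} for $W=0$, it extends to a map $\bar f:Q\to\Omega$.

By local finiteness, each $y\in\Zt$ is the centre of an open ball $B_y$ of radius at most $\delta$ such that every $\D(\ell)$, $\ell\in\A$, which meets $B_y$ contains $y$. Divide $Q$ into small congruent cubes and take the standard (Freudenthal) triangulation $K$. Each vertex has at most $2(2^{i+1}-1)\leq2^p$ neighbours. If the cubes are small enough, the following conditions hold.
\begin{itemize}
\item[(a)] The points $z_v=\bar f(v)$ satisfy $d(z_v,z_w)<\delta$ for adjacent $v,w$.
\item[(b)] If all vertices of a simplex lie on $\partial Q$, then $f$ maps them into a single ball $B_y$.
\item[(c)] If $v\in\partial Q$ is a vertex and $f(v)\in\D(\ell)$ with $\ell\in\A$, then $f$ maps the closed star of $v$ in $\partial Q$ into $N_\ell$.
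\end{itemize}
Here (a) and (b) follow from compactness. For (c), note that only finitely many $\D(\ell)$ meet the image of $f$, and that the compact set $f^{-1}(\D(\ell))$ lies in the open set $f^{-1}(N_\ell)$.

Let $K_0$ be the set of vertices on $\partial Q$. For $v\in K_0$ choose a label $a(v)$ with $f(v)\in\D(a(v))$. If $\sigma$ has all its vertices in $K_0$, then $\D(W_\sigma)$ contains the centre $y$ of the ball given by (b). So Proposition~\ref{prop:label} applies, and $a$ extends to a simplicial map $a:K\to\Nv$.

Let $u$ be a point of a simplex $\sigma\subset\partial Q$. By (c) we have $f(u)\in N_{a(v)}$ for every vertex $v$ of $\sigma$. In view of \eqref{eq:nu}, the points $a(u)$ and $\nu(f(u))$ lie in a common simplex of $\Nv$. Thus $\nu\circ f$ is linearly homotopic to $a|_{\partial Q}$, which extends over $Q$. Hence $\nu\circ f$ is null-homotopic, and so is $f$.
\end{proof}

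\subsection{The top homology}

\begin{proposition}\label{prop:top}
The group $H_{p-1}(\Zt,\Z)$ has infinite rank.
\end{proposition}

\begin{proof}
We first find $p+1$ linearly independent lines in $\A$, any $p$ of which have positive span.

The set $\Omega$ is connected by Proposition~\ref{prop:thick}, and it is unbounded because it is $\Gamma$-invariant. So there are $n>p$ points $z_1,\dots,z_n\in\Omega$ with
\[
d(z_k,z_{k+1})<\delta/p,\qquad d(z_1,z_n)>2C+2\delta,
\]
where $C$ is the constant of Lemma~\ref{lem:tilt}(ii). Call a set of $p+1$ consecutive integers in $\{1,\dots,n\}$ a window. Let $K$ be the complex whose simplices are the proper subsets of the windows. Each vertex has at most $2p\leq2^p$ neighbours. We apply Proposition~\ref{prop:label} with $K_0=\emptyset$. Then any $p$ labels in a window span a positive subspace of dimension $p$.

Suppose that the labels of every window span a space of dimension $p$. Consecutive windows have $p$ elements in common, so all windows span the same space $W$. By Proposition~\ref{prop:label}(i) and Lemma~\ref{lem:tilt}(ii), the point $W^\perp$ has distance at most $C+\delta$ from both $z_1$ and $z_n$. This is impossible. Hence the labels $\ell_0,\dots,\ell_p$ of some window are linearly independent.

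The spans of the non-empty proper subsets of $\{\ell_0,\dots,\ell_p\}$ are positive and pairwise distinct. They form a subcomplex of $\mathcal P$ isomorphic to the barycentric subdivision of the boundary of a $p$-simplex. Its fundamental cycle $c$ is a non-zero $(p-1)$-cycle of $\mathcal P$. Each simplex of $c$ has a vertex which is a positive $p$-plane, that is, a point of $\D$. As $\Gamma$ acts properly on $\D$, infinitely many translates of $c$ have pairwise no $(p-1)$-simplex in common. Since $\mathcal P$ has no $p$-simplices, they are linearly independent in homology. We conclude by Lemma~\ref{lem:poset}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:wedge}]
Call $Z(\ell)$ exceptional if the orbit $\Gamma\ell$ is not dense. By Proposition~\ref{prop:dense} there are finitely many such cycles. Any $Z$ as in Theorem~\ref{thm:main} comes from a dense arrangement.

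By Lemma~\ref{lem:poset} and Proposition~\ref{prop:conn}, the space $\Zt$ has the homotopy type of a $(p-2)$-connected complex of dimension at most $p-1$, and hence that of a wedge of $(p-1)$-spheres. By Proposition~\ref{prop:top} there are infinitely many spheres. This proves Theorem~\ref{thm:wedge}. Since $\D$ is contractible, the pair $(\D,\Zt)$ is $(p-1)$-connected but not $p$-connected. The same then holds for the pair $(X,Z)$ which it covers.
\end{proof}

\section{Restriction maps}

Let $Z$ be as in Theorem~\ref{thm:main}. By analogy with the Steinberg module we write
\[
\St=H_{p-1}(\Zt,\Z).
\]
For a subgroup $\Gamma'\subset\Gamma$ of arbitrary index put $X'=\Gamma'\backslash\D$ and $Z'=\Gamma'\backslash\Zt$.

\begin{theorem}\label{thm:ext}
For every $\Gamma'$-module $M$ and every $i$ we have
\[
H^i(X',Z';M)\simeq\operatorname{Ext}^{\,i-p}_{\Z\Gamma'}(\St,M).
\]
In particular, this group vanishes for $i<p$, and there is an exact sequence
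\[
0\to H^{p-1}(X',M)\to H^{p-1}(Z',M)\to\Hom_{\Gamma'}(\St,M)\to H^p(X',M)\to H^p(Z',M).
\]
\end{theorem}

\begin{proof}
The singular chain complex of the pair $(\D,\Zt)$ consists of free $\Z\Gamma'$-modules, and applying $\Hom_{\Gamma'}(\,\cdot\,,M)$ to it computes the left hand side. By Theorem~\ref{thm:wedge} its only non-zero homology group is $\St$, in degree $p$. It is therefore homotopy equivalent to a free resolution of $\St$, shifted by $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coh}]
The statement on cohomology follows from Theorem~\ref{thm:ext}. The statement on $\pi_0$ and $\pi_1$ holds because the covering $\Zt\to Z'$ has group $\Gamma'$, while $\Zt$ is connected, and simply connected for $p\geq3$.
\end{proof}

For compact quotients we draw two further consequences. The first is an analogue of the Andreotti--Frankel theorem. The second concerns the immersed manifold
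\[
\widehat Z'=\bigsqcup_{\ell\in\Gamma'\backslash\A}\Gamma'_\ell\backslash\D(\ell)\longrightarrow Z',
\]
where $\Gamma'_\ell$ is the stabilizer of $\ell$.

\begin{corollary}\label{cor:oda}
Assume that $X$ is compact and that $\Gamma'$ has finite index in $\Gamma$.
\begin{itemize}
\item[(i)] For every $\Gamma'$-module $M$ we have $H_k(X'\setminus Z',M)=0$ for $k>\dim_\R X-p$.
\item[(ii)] If $\K=\C$, then $H^i(X',\Q)\to H^i(\widehat Z',\Q)$ is injective for $i\leq p-1$.
\end{itemize}
\end{corollary}

\begin{proof}
Since $G$ is connected, $X'$ is orientable. So (i) follows from Theorem~\ref{thm:ext} by Poincar\'e--Lefschetz duality. In (ii), the spaces $X'$ and $\widehat Z'$ are smooth projective varieties, and $Z'$ is the image of $\widehat Z'$. By \cite[Proposition 8.2.7]{De}, the maps from $H^i(X',\Q)$ to $H^i(Z',\Q)$ and to $H^i(\widehat Z',\Q)$ then have the same kernel. Now apply Corollary~\ref{cor:coh}.
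\end{proof}

\begin{remark}\label{rem:torsion}
Part (ii) fails for torsion coefficients, whichever single cycle one takes. Suppose that $\Gamma$ acts trivially on $L/mL$ for some $m\geq3$, and let $\ell=\lambda\K$ with $\lambda\in L$ positive. By the Borel density theorem, $\Gamma$ does not fix $\lambda$. Let $k\geq1$ be maximal with $\gamma\lambda-\lambda\in m^kL$ for all $\gamma\in\Gamma$. Then
\[
\Gamma\longrightarrow L/mL,\qquad\gamma\longmapsto m^{-k}(\gamma\lambda-\lambda),
\]
is a non-zero homomorphism. The group $\Gamma_\ell$ acts on the definite lattice $L\cap\ell$ through a finite group which is trivial modulo $m$. By Minkowski's lemma it fixes $\lambda$. We thus obtain a non-zero class in $H^1(X,L/mL)$ which vanishes on $\Gamma_\ell\backslash\D(\ell)$. Unless $Z(\ell)$ is exceptional, Corollary~\ref{cor:coh} shows that this class is non-zero on $Z(\ell)$. It is detected by loops that pass from one sheet of the cycle to another.
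\end{remark}

\end{document}
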